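\documentclass[12pt]{article}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\OPT}{OPT}
\allowdisplaybreaks

\begin{document}

\title{The Factor Two in Metric Min-Sum Clustering:\\ Hardness and a Matching Bicriteria Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

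\begin{abstract}
Metric $k$-minsum clustering asks for a partition of a metric space into $k$ clusters with the
smallest total distance between points that share a cluster. We show that no polynomial time
algorithm approximates it within a factor of $2-\eps$, unless 3-SAT with $N$ clauses can be solved
in time $2^{O(N^{4/5})}$. The best previous hardness factor was $1.415$. The new one exceeds the
approximation threshold $1+2/e$ of $k$-median.

More generally, a polynomial time algorithm that may use $\beta k$ clusters cannot guarantee
$(2-\eps)/\beta$ times the optimal cost of $k$ clusters. For every $\beta\ge 32$ we give a polynomial
time algorithm that guarantees $(2+\eps)/\beta$ times this cost, so in this range the approximation
threshold is exactly $2/\beta$. In quasi-polynomial time the ratio improves to $(1+32/\beta+\eps)/\beta$.
The threshold for $1\le\beta<32$ remains open.
\end{abstract}

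\section{Introduction}\label{sec:intro}

\paragraph{Problem statement and motivation.}
Let $(A,d)$ be a semi-metric space on $n$ points. The min-sum cost of a partition $\mathcal C$ of $A$ is
$$
\cost(\mathcal C)=\sum_{C\in\mathcal C}\ \sum_{x,y\in C}d(x,y).
$$
We write $\OPT_k$ for the least cost of a partition into at most $k$ clusters. For small $k$ this value
can be approximated arbitrarily well. Fernandez de la Vega et al.~\cite{FKKR03} gave an approximation
scheme for constant $k$, and Karthik, Lee, Rabani, Schwiegelshohn, and Zhou~\cite{KLRSZ26} recently
gave one that runs in time $f(k,\eps)\cdot n^{1+o(1)}$. They point out that min-sum is far less well
understood than the center-based objectives, and that for small $k$ it seems to be easier than $k$-median.

This paper concerns unrestricted $k$. For $k$-median the optimal polynomial time ratio is now known to be
$1+2/e\approx 1.736$~\cite{OAI26a}. For min-sum the best published bounds are an $O(\log n)$
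approximation~\cite{BFSS19}, a constant factor approximation that uses $O(k)$ clusters~\cite{BCR01}, and
NP-hardness within a factor of $1.415$~\cite{CKL21}. We know of no matching upper and lower bounds,
with or without extra clusters.

\paragraph{Our results.}
For a constant $\beta\ge1$, a \emph{$(\beta,\alpha)$-approximation algorithm} receives $(A,d)$ and $k$, and
returns at most $\beta k$ clusters of cost at most $\alpha\cdot\OPT_k$. The usual notion of approximation
is the case $\beta=1$. Our lower bound assumes the Satisfiability Hypothesis of Stearns and
Hunt~\cite{SH90} (Hypothesis~\ref{hyp:SH}), which says that 3-SAT requires time $2^{N^{1-o(1)}}$.

\begin{theorem}[Informal version of Theorem~\ref{thm:gap}]\label{thm:hard}
Assume the Satisfiability Hypothesis. For every $\beta\ge1$ and $\eps>0$, metric $k$-minsum clustering has no
polynomial time $\left(\beta,\frac{2-\eps}{\beta}\right)$-approximation algorithm, even if all distances between
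distinct points are $1$ or $2$. In particular, it has no polynomial time $(2-\eps)$-approximation algorithm.
\end{theorem}

Thus the comparison made in~\cite{KLRSZ26} is reversed for large $k$: min-sum is strictly harder to
approximate than $k$-median. The theorem also shows that $(2-\eps)k$ clusters do not suffice to match the cost
$\OPT_k$ in polynomial time. Our main algorithmic result shows that the lower bound is exact for all $\beta\ge32$.

\begin{theorem}\label{thm:main}
For every $\beta\ge32$ and $\eps>0$, metric $k$-minsum clustering has a randomized polynomial time
$\left(\beta,\frac{2+\eps}{\beta}\right)$-approximation algorithm.
\end{theorem}

With slightly more time the factor $2$ can be beaten.

\begin{theorem}\label{thm:quasi}
For every $\beta\ge32$ and $\eps>0$, metric $k$-minsum clustering has a randomized
$\left(\beta,\frac{1+32/\beta+\eps}{\beta}\right)$-approximation algorithm that runs in time $n^{O(\log n)}$.
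\end{theorem}

Consequently, for $\beta>32$ the bound of Theorem~\ref{thm:hard} cannot be proved as NP-hardness, unless NP has
randomized quasi-polynomial time algorithms. Throughout the paper distances are rational, running times omit a
polynomial factor in their encoding length, and randomized algorithms succeed with high probability.

We do not determine the threshold for $1\le\beta<32$. In particular, we do not obtain a $(2+\eps)$-approximation
with exactly $k$ clusters on all inputs. We conjecture that the threshold is $2/\beta$ for every $\beta\ge1$.

\paragraph{Technical contribution for the algorithm.}
The standard way to handle the min-sum objective, due to Guttmann-Beck and Hassin~\cite{GH98}, routes every
pair of a cluster through a center. This loses a factor of $2$, which is all that we can afford. Rounding a
relaxation of the resulting center-based problem loses more. If we sample clusters from a fractional solution, the
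number of times a point is covered fluctuates. Some points are not covered at all, and they need clusters
of their own. These losses shrink as $\beta$ grows, but they do not vanish for any fixed $\beta$.

We show that the two kinds of loss can be made to fall on different pairs of points. A fractional cluster
is a vector $p\in[0,1]^A$, and a point is \emph{light} in $p$ if its entry is below a small constant. Otherwise it is
\emph{heavy}. We construct fractional clusters that lose the factor of $2$ only on pairs of light points.
To do so, we solve a linear program that describes a random cluster, and we reveal random members of this
cluster one at a time. The vector $p$ consists of the conditional probabilities of membership. After a constant number of
steps, the heavy points are nearly independent of the next member, so pairs with a heavy endpoint are charged almost exactly.
Pairs of light points are routed through the next light member.

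We then round in a way that loses essentially nothing on pairs of light points. The light entries of a point are spread over
many clusters, so their sampled total is concentrated. Three difficulties remain. Firstly, a point can be heavy in
some clusters and light in others, and its light entries must absorb the fluctuation of its heavy ones. We inflate
the heavy entries slightly, so that the multiplier of the light entries has second moment at most $1$.
Secondly, uncovered points need reserve clusters. We construct a reserve whose size is proportional to the
\emph{fraction} of heavy mass in the fractional clusters, rather than to $k$. Thirdly, the reserve uses part of
the budget of $\beta k$ clusters. We lower the sampling rate of each fractional cluster in proportion to its
heavy fraction. Every resulting loss is charged to pairs that have the factor of $2$ to spare.

\paragraph{Technical contribution for the lower bound.}
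As in~\cite{GI03,CKL21}, we turn a graph into a metric by giving edges length $1$ and non-edges length $2$. A gap
of $2$ follows if it is hard to distinguish graphs that can be nearly partitioned into cliques of size $m$ from
graphs in which every set of $\Omega(m)$ vertices is sparse. Manurangsi~\cite{Man17} proved such a gap for a
\emph{single} clique, whose location is of course unknown to the reduction. We place a copy of his graph on each line
of a family of lines in $\FF_q^4$, so that every point plays the role of every vertex exactly once. Wherever the clique
is, its copies cover the space uniformly. The directions of the lines lie on the moment curve, and this prevents
different copies from combining into a dense subgraph.

\paragraph{Further motivation.}
Extra clusters have a natural price for this objective. Splitting each cluster at random into $b$ parts divides the expected cost
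by $b$, so $1/\beta$ is the benchmark against which $\beta k$ clusters should be measured. For the same reason,
Theorem~\ref{thm:main} gives a guarantee without extra clusters at most scales, provided that the aspect ratio is $n^{o(1)}$.

\begin{corollary}\label{cor:most}
For every $\eps\in(0,1)$ there is a randomized polynomial time algorithm with the following property. On every metric of
aspect ratio $\Delta$, for all but $O(\eps^{-1}\log(2\Delta))$ of the powers of two $k\le n$, it returns
at most $k$ clusters of cost at most $(2+\eps)\OPT_k$.
\end{corollary}

\paragraph{Related work.}
Czumaj and Sohler~\cite{CS10} gave a sublinear time constant factor approximation for slowly growing $k$. Banerjee et
al.~\cite{BOR21} used a linear program over clusters to get a constant factor while discarding a small fraction of
the points. Dallal and Krauthgamer~\cite{DK26} studied coresets and dimension reduction. Guruswami and Indyk~\cite{GI03}
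were the first to prove APX-hardness.

Several of our tools come from earlier work. Conditioning to remove correlations is due to Barak et al.~\cite{BRS11} and to
Raghavendra and Tan~\cite{RT12}. Applying it to the moments of a single cluster of prescribed size comes from correlation
clustering~\cite{CLLN23,CCLLNV24}. There, a preclustering step limits the candidate members of a cluster, and no such
limit is available here. Lemma~\ref{lem:JV} is the primal-dual algorithm of Jain and Vazirani~\cite{JV01} with a suitable
pruning order. That algorithm was first adapted to min-sum by Bartal et al.~\cite{BCR01}. Selecting disjoint balls by increasing
radius is the standard filtering step, as in~\cite{CGTS02}. The reduction of~\cite{Man17} builds on birthday
repetition~\cite{AIM14,BKRW17}. The contrast between Theorems~\ref{thm:hard} and~\ref{thm:quasi} parallels the one known for
additive approximation of the densest subgraph of a given size~\cite{Bar15,BKRW17}.

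The lower bounds of~\cite{KLRSZ26} assume SETH and Gap-ETH. A recent preprint~\cite{OAI26b} announces that
the Exponential Time Hypothesis is false, which would refute both. We therefore use the weaker Satisfiability Hypothesis;
see also~\cite{MIT26}.

\section{The Approximation Algorithm}\label{sec:alg}

\subsection{Preliminaries}\label{sec:prelim}

For vectors $p,q\in\RR_{\ge0}^A$ and a point $x\in A$, put
$$
|p|=\sum_{y}p(y),\qquad D(x,p)=\sum_y p(y)d(x,y),\qquad
\langle p,q\rangle=\sum_{x,y}p(x)q(y)d(x,y),\qquad Q(p)=\langle p,p\rangle .
$$
The cost of a cluster is the value of $Q$ on its indicator vector. We write $u_+=\max\{u,0\}$. Multiplying
$d(x,y)\le d(x,s)+d(s,y)$ by $p(x)p(y)q(s)$ and summing gives
\begin{equation}\label{eq:triangle}
|q|\cdot Q(p)\le 2|p|\cdot\langle p,q\rangle .
\end{equation}

\begin{lemma}\label{lem:soft}
Let $q_1,\dots,q_K\in\RR_{\ge0}^A$ satisfy $\sum_i q_i(x)\ge\omega>0$ for all $x\in A'\subseteq A$. One can compute in
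polynomial time a partition of $A'$ into at most $K$ clusters of cost at most $\omega^{-2}\sum_iQ(q_i)$.
\end{lemma}

\begin{proof}
Assign each $x\in A'$ independently to cluster $i$ with probability $q_i(x)/\sum_jq_j(x)\le q_i(x)/\omega$. As
$d(x,x)=0$, the expected cost satisfies the bound. Apply the method of conditional expectations.
\end{proof}

In particular, for an integer $b\ge1$, we can split every cluster of a partition into $b$ parts and divide the cost by at least $b$.

\begin{definition}\label{def:frac}
A \emph{fractional $k$-clustering} is a finite family of vectors $p\in[0,1]^A$ with $|p|\ge1$, together with weights
$z_p>0$, such that $\sum_pz_p\le k$ and $\sum_pz_p\,p(x)=1$ for every $x\in A$.
\end{definition}

\begin{definition}\label{def:light}
For $\theta>0$, the \emph{light part} $p^\theta$ of $p$ keeps the entries that are smaller than $\theta$ and replaces
the others by $0$. The \emph{heavy cost} of $p$ is $H_\theta(p)=Q(p)-Q(p^\theta)$.
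\end{definition}

\subsection{Overview}\label{sec:overview}

The algorithm has three stages. We state their guarantees here, deduce the results of the introduction,
and prove the guarantees in Sections~\ref{sec:frac} to~\ref{sec:sample}.

\paragraph{Stage 1: fractional clustering.}
This stage computes a fractional clustering whose cost is within a factor of about $2$ of the optimum, even when every pair
with a heavy endpoint is counted twice.

\begin{theorem}\label{thm:frac}
For rational $\eps,\theta\in(0,\frac12]$, one can compute in time $n^{O(\eps^{-16}\log(1/\theta))}$ a fractional $k$-clustering with
$$
\sum_pz_p\bigl(Q(p)+H_\theta(p)\bigr)\le(2+\eps)\OPT_k .
$$
\end{theorem}

\paragraph{Stage 2: reserve clusters.}
This stage prepares clusters for the points that Stage 3 will miss. Fix a fractional $k$-clustering and a number
$\delta\le\frac1{300}$ whose reciprocal is a positive integer, and put $\theta=\delta^4$. Let
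$$
\sigma(x)=\sum_pz_p\frac{p(x)}{|p|},\qquad\text{so that}\qquad \sum_x\sigma(x)\le k .
$$
Let $a_p=p-p^\theta$ be the heavy part of $p$. We discard a light entry if its cluster is unusually small for the point.
Precisely, let $g_p(x)=p^\theta(x)$ if $\sigma(x)|p|\ge\delta$, and let $g_p(x)=0$ otherwise. Define
$$
w(x)=\sum_pz_pa_p(x),\quad v(x)=\sum_pz_pg_p(x),\quad h_p=1-\frac{|g_p|}{|p|},\quad R(p)=Q(p)-Q(g_p).
$$
A discarded entry has $1<\delta/(\sigma(x)|p|)$, so the discarded entries of $x$ have total weight at most $\delta$. Hence
\begin{equation}\label{eq:wv}
1-\delta\le w(x)+v(x)\le1 .
\end{equation}
We also have
\begin{equation}\label{eq:HR}
\langle a_p,p\rangle\le H_\theta(p)\le R(p)\qquad\text{and}\qquad h_p\,Q(g_p)\le R(p).
\end{equation}
Indeed, $H_\theta(p)=\langle a_p,p+p^\theta\rangle$ and $g_p\le p^\theta$, while Equation~\eqref{eq:triangle} gives
$|p-g_p|\,Q(g_p)\le2|g_p|\langle g_p,p-g_p\rangle\le|p|\,R(p)$. We denote the weighted totals by
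$$
\bQ=\sum_pz_pQ(p),\qquad\bH=\sum_pz_pH_\theta(p),\qquad\bR=\sum_pz_pR(p),\qquad\bh=\sum_pz_ph_p .
$$
Finally, let $A_1=\{x\colon w(x)\ge\frac23\}$ and $A_2=A\setminus A_1$.

\begin{theorem}\label{thm:reserve}
One can compute, in time polynomial in the size of the fractional clustering, partitions $\mathcal B_1$ of $A_1$ and
$\mathcal B_2$ of $A_2$ with
$$
|\mathcal B_1|+|\mathcal B_2|\le8\bh+28\delta k,\qquad\cost(\mathcal B_1)\le1800\,\bH,\qquad
\cost(\mathcal B_2)\le192\,\bQ/\delta .
$$
\end{theorem}

\paragraph{Stage 3: sampling.}
This stage samples fractional clusters, distributes the points among them, and sends the remaining points to the reserve.

\begin{theorem}\label{thm:round}
For every $\beta\ge32$ and $\eps\in(0,1)$ there are constants $\delta$ and $k_0$ with the following property. Given a fractional
$k$-clustering with $k\ge k_0$, a randomized algorithm, running in time polynomial in its size, returns with high probability
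at most $\beta k$ clusters of cost at most
$$
\frac{1+\eps}{\beta}\left(\bQ+\frac{32}{\beta}\,\bH\right).
$$
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:quasi}]
Let $\eps'>0$ be sufficiently small in terms of $\eps$, and take $\delta$ and $k_0$ from Theorem~\ref{thm:round} for $\beta$ and $\eps'$.
If $k<k_0$, compute a $(1+\eps')$-approximate $k$-clustering by~\cite{FKKR03}, and split every cluster into
$\lfloor\beta\rfloor$ parts. The cost is at most $(1+\eps')(1+2/\beta)\OPT_k/\beta$, which suffices for both theorems. So assume that $k\ge k_0$.

For Theorem~\ref{thm:main}, apply Theorem~\ref{thm:frac} with $\eps'$ and $\theta=\delta^4$, and then Theorem~\ref{thm:round}.
As $32/\beta\le1$, the cost is at most $(1+\eps')(2+\eps')\OPT_k/\beta$.

For Theorem~\ref{thm:quasi}, apply Theorem~\ref{thm:frac} with the threshold $\theta'=\eps'/n$ instead. This takes time $n^{O(\log n)}$.
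Now $|p^{\theta'}|\le\eps'|p|$, so Equation~\eqref{eq:triangle} gives
$Q(p^{\theta'})\le2\eps'\langle p^{\theta'},p\rangle\le2\eps'Q(p)$. Therefore $(2-2\eps')\bQ\le(2+\eps')\OPT_k$.
Apply Theorem~\ref{thm:round} and use $\bH\le\bQ$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:most}]
Scale the smallest distance to $1$, and let $\Phi_j=2^j\OPT_{2^j}$ for $1\le2^j\le n/2$. By splitting, this sequence is
non-increasing. It lies between $n^2/2$ and $\Delta n^2$, because $\OPT_k\ge n^2/k-n$. For $k=2^j\ge32$, apply Theorem~\ref{thm:main} to
$k/32$, with $\beta=32$ and accuracy $\eps/4$. We get at most $k$ clusters of cost at most
$(2+\eps/4)(\Phi_{j-5}/\Phi_j)\OPT_k$. The ratios $\Phi_{j-5}/\Phi_j$ are at least $1$, and their product is at most $(2\Delta)^5$.
So only $O(\eps^{-1}\log(2\Delta))$ of them exceed $1+\eps/4$.
\end{proof}

\subsection{Computing the Fractional Clustering}\label{sec:frac}

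This section proves Theorem~\ref{thm:frac}. Put
$$
\gamma=\frac\eps4,\qquad\eta=\left(\frac{\gamma^2}{288}\right)^2,\qquad
\Lambda=1+\frac{16\ln(1+1/\theta)}{\eta^2},\qquad T=\left\lceil\frac{\Lambda}{\eta^2}\right\rceil .
$$

\paragraph{The linear program.}
A \emph{type} is a triple $\tau=(m,c,r)$, where $m\in\{1,\dots,n\}$, $c\in A$, and $r=2^{-i}d(x,y)$ for some $x,y\in A$ and some integer
$0\le i\le\lceil\log_2n\rceil$. There is a variable $Z(\tau,S)\ge0$ for every type $\tau$ and every $S\subseteq A$ with $|S|\le T+2$.
It stands for the number of clusters of type $\tau$ that contain $S$. We require $\sum_\tau Z(\tau,\emptyset)\le k$, and
$\sum_\tau Z(\tau,\{x\})=1$ for every $x$. For every $\tau=(m,c,r)$ and every $S$ with $|S|\le T+1$, we also require
\begin{align}
Z(\tau,S\cup\{x\})&\le Z(\tau,S)\qquad\text{for all }x\in A,\label{eq:mono}\\
\sum_{x\in A}Z(\tau,S\cup\{x\})&=m\cdot Z(\tau,S),\label{eq:size}\\
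\sum_{x\in A}Z(\tau,S\cup\{x\})\,d(x,c)&\le mr\cdot Z(\tau,S).\label{eq:radius}
\end{align}
The objective is to minimize
\begin{equation}\label{eq:obj}
\sum_{\tau=(m,c,r)}\Bigl(\sum_{x,y}Z(\tau,\{x,y\})\,d(x,y)+\gamma m^2r\cdot Z(\tau,\emptyset)\Bigr).
\end{equation}

\begin{claim}\label{cl:lp}
The optimal value of the linear program is at most $(1+2\gamma)\OPT_k$.
\end{claim}

\begin{proof}
Consider a nonempty cluster $C$ of an optimal clustering. Let $c\in A$ minimize the average distance to the points of $C$, and let $\bar r$ be this
average. Then $\cost(C)\ge|C|^2\bar r$. The largest distance from $c$ to a point of $C$ lies in $[\bar r,n\bar r]$, so some admissible $r$ lies in
$[\bar r,2\bar r]$. Give $C$ the type $(|C|,c,r)$, and let $Z(\tau,S)$ count the clusters of type $\tau$ that contain $S$. All the constraints
hold, and $C$ contributes at most $(1+2\gamma)\cost(C)$ to the objective.
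\end{proof}

\paragraph{Revealing members.}
Fix an optimal solution and a type $\tau=(m,c,r)$ with $Z(\tau,\emptyset)>0$, and omit $\tau$ from the notation. When $Z(S)>0$ and the
variables involved exist, define
$$
p_S(x)=\frac{Z(S\cup\{x\})}{Z(S)},\qquad\mu_S=\frac{p_S}{m},\qquad\pi_S(x,y)=\frac{Z(S\cup\{x,y\})}{m^2Z(S)} .
$$
By Equations~\eqref{eq:mono} and~\eqref{eq:size}, $p_S\in[0,1]^A$, the vector $\mu_S$ is a probability distribution, and $\pi_S$ is a symmetric
distribution on pairs with marginals $\mu_S$. If $\mu_S(x)>0$, then $\pi_S(x,y)=\mu_S(x)\mu_{S\cup\{x\}}(y)$.

A \emph{step} from $S$ draws $s$ from $\mu_S$ and moves to $S\cup\{s\}$. Equation~\eqref{eq:size}, applied to $S\cup\{x\}$ and to
$S\cup\{x,y\}$, gives
\begin{equation}\label{eq:martingale}
\E_s\,p_{S\cup\{s\}}=p_S\quad(|S|\le T),\qquad\E_s\,\pi_{S\cup\{s\}}=\pi_S\quad(|S|\le T-1).
\end{equation}

If $r=0$, then $Q(p_\emptyset)=0$ by Equation~\eqref{eq:radius}, and we take no steps. Assume now that $r>0$. Put $M=32r/\gamma$ and
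$\bar d=\min\{d/M,1\}$. Then $\bar d$ is a semi-metric, and $d=M\bar d+(d-M)_+$. For a distribution $\nu$, let
$\bar Q(\nu)=\sum_{x,y}\nu(x)\nu(y)\bar d(x,y)\in[0,1]$.

\begin{definition}\label{def:stable}
Let $|S|\le T$, let $L=\{x\colon p_S(x)<\theta\}$, and let $e_s=\sum_{x\notin L}|\mu_{S\cup\{s\}}(x)-\mu_S(x)|$. The set $S$ is
\emph{stable} if
$$
(i)\ \ \E_s\,e_s\le\eta\qquad\text{and}\qquad(ii)\ \ \E_s\,\bar Q(\mu_{S\cup\{s\}})\ge\bar Q(\mu_S)-\eta .
$$
\end{definition}

Start at $\emptyset$, and take steps until the current set is stable or $T$ steps have been taken. Let $S^*$ be the final set.

\begin{lemma}\label{lem:stop}
The set $S^*$ is stable with probability at least $1-\eta$.
\end{lemma}

\begin{proof}
Let $\psi(u)=(u+\theta)\ln(1+u/\theta)-u$ and $\Psi(S)=\frac1m\sum_x\psi(p_S(x))$. As $\psi(0)=0$ and $\psi'(u)=\ln(1+u/\theta)$, we have
$0\le\Psi\le\ln(1+1/\theta)$. For $u,u'\ge0$, the inequality $\ln t\ge2(1-t^{-1/2})$ gives
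$$
\psi(u')-\psi(u)-\psi'(u)(u'-u)=(u'+\theta)\ln\frac{u'+\theta}{u+\theta}-(u'-u)\ge\left(\sqrt{u'+\theta}-\sqrt{u+\theta}\right)^2 .
$$
If $u\ge\theta$, the right-hand side is at least $(u'-u)^2/(2u'+6u)$. Take $u=p_S(x)$ and $u'=p_{S\cup\{s\}}(x)$, and sum over $x$.
The linear terms have mean zero by Equation~\eqref{eq:martingale}, and the denominators sum to at most $8m$. By the Cauchy--Schwarz inequality,
$$
\E_s\Psi(S\cup\{s\})-\Psi(S)\ge\tfrac18\E_s\,e_s^2\ge\tfrac18\left(\E_s\,e_s\right)^2 .
$$
Consider the potential $16\eta^{-2}\Psi(S)-\bar Q(\mu_S)$, which ranges over an interval of length $\Lambda$. If ($i$) fails, a step raises
it in expectation by at least $2-1\ge\eta$. If ($ii$) fails, a step raises it in expectation by at least $\eta$. So the expected number of steps is
at most $\Lambda/\eta$, and $T$ steps are taken with probability at most $\Lambda/(\eta T)\le\eta$.
\end{proof}

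The next lemma is the only place where the factor of $2$ is lost.

\begin{lemma}\label{lem:stable}
Let $S$ be stable. Split $\bar Q(\mu_S)=a+b$, where $b$ is the contribution of the pairs in $L\times L$, and split
$\E_{\pi_S}\bar d=a^*+b^*$ in the same way. Then $a\le a^*+2\eta$ and $b\le2b^*+\sqrt{7\eta}$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_S$, $\mu^s=\mu_{S\cup\{s\}}$, $\pi=\pi_S$, and $f=\mu(L)$. By the symmetry of $\pi$ and condition ($i$),
\begin{equation}\label{eq:sym}
\sum_{s\notin L}\mu(s)\,\|\mu^s-\mu\|_1=\sum_{x\notin L}\sum_{y\in A}|\pi(x,y)-\mu(x)\mu(y)|=\E_s\,e_s\le\eta .
\end{equation}
For any distribution $\nu$, split $\bar Q(\nu)=a(\nu)+b(\nu)$ according to the same set $L$. Thus
\begin{equation}\label{eq:a}
a(\nu)=\sum_{x\notin L}\nu(x)\sum_{y\in A}\nu(y)\bigl(1+\mathbf 1[y\in L]\bigr)\bar d(x,y).
\end{equation}
The same formula with $\pi(x,y)$ in place of $\nu(x)\nu(y)$ gives $a^*$. So Equation~\eqref{eq:sym} proves the first assertion.

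For the second assertion we bound $\E_s\bar Q(\mu^s)$ from above. In Equation~\eqref{eq:a} for $\nu=\mu^s$, the inner sum is at most $2$.
Replacing the outer factor $\mu^s(x)$ by $\mu(x)$ therefore changes the value by at most $2e_s$, and it leaves an expression that is linear in $\mu^s$.
As $\E_s\mu^s=\mu$, we get
$$
\E_s\,a(\mu^s)\le a+2\eta .
$$
For $s\notin L$ we use $b(\mu^s)\le b+2\|\mu^s-\mu\|_1$. For $s\in L$ we use the triangle inequality through $s$, together with $\mu^s(L)\le f+e_s$:
$$
b(\mu^s)\le2\mu^s(L)\sum_{y\in L}\mu^s(y)\bar d(s,y)\le2f\sum_{y\in L}\mu^s(y)\bar d(s,y)+2e_s .
$$
Averaging these two bounds over $s$ and using Equation~\eqref{eq:sym},
$$
\E_s\,b(\mu^s)\le(1-f)b+2fb^*+4\eta .
$$
Condition ($ii$) now gives $a+b-\eta\le a+(1-f)b+2fb^*+6\eta$, that is, $f(b-2b^*)\le7\eta$. Also $b-2b^*\le b\le f$. So if
$b-2b^*$ is positive, its square is at most $7\eta$.
\end{proof}

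The long distances are insensitive to correlations, whether or not $S$ is stable.

\begin{lemma}\label{lem:long}
If $|S|\le T$ and $Z(S)>0$, then $\E_{\mu_S\otimes\mu_S}(d-M)_+\le\E_{\pi_S}(d-M)_++\gamma r/2$.
\end{lemma}

\begin{proof}
Let $\varphi(u)=(u-M)_+$ and $r_x=d(x,c)$. We claim that
$$
|\varphi(d(x,y))-\varphi(r_x)-\varphi(r_y)|\le2r_y\mathbf 1[r_x>M/2]+2r_x\mathbf 1[r_y>M/2].
$$
Indeed, suppose that $r_x\ge r_y$. If $r_x\le M/2$, the left-hand side is $0$. Otherwise, use $|\varphi(d(x,y))-\varphi(r_x)|\le r_y$ and
$\varphi(r_y)\le r_y$. Under either of the two distributions, Equation~\eqref{eq:radius} gives $\E[r_y\mid x]\le r$ and $\Pr[r_x>M/2]\le2r/M$,
and likewise with $x$ and $y$ exchanged. So the right-hand side has mean at most $8r^2/M=\gamma r/4$. The mean of
$\varphi(r_x)+\varphi(r_y)$ is the same under both distributions, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
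For each type $\tau$ with $Z(\tau,\emptyset)>0$ and each possible final set $S$, output the vector $p_S$ with weight
$Z(\tau,\emptyset)\Pr[S^*=S]$. The weights sum to at most $k$. By Equation~\eqref{eq:martingale}, $\E p_{S^*}=p_\emptyset$, so the weighted
entries of $x$ sum to $\sum_\tau Z(\tau,\{x\})=1$. Thus the output is a fractional $k$-clustering. Solving the linear program and enumerating all
sequences of steps take time $n^{O(T)}$.

Fix a type with $r>0$, and split $\bar Q(\mu_S)=a+b$ as in Lemma~\ref{lem:stable}. The quantity $Q+H_\theta$ counts pairs of light points once and all
other pairs twice, so
$$
Q(p_S)+H_\theta(p_S)\le m^2\left(M(2a+b)+2\E_{\mu_S\otimes\mu_S}(d-M)_+\right).
$$
If $S$ is stable, Lemma~\ref{lem:stable} gives $2a+b\le2\E_{\pi_S}\bar d+7\sqrt\eta$. In any case $2a+b\le2$. By Lemmas~\ref{lem:stop}
and~\ref{lem:long}, and since $\E\pi_{S^*}=\pi_\emptyset$,
$$
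\E\bigl[Q(p_{S^*})+H_\theta(p_{S^*})\bigr]\le m^2\left(2\E_{\pi_\emptyset}d+\gamma r+9M\sqrt\eta\right)
=2m^2\left(\E_{\pi_\emptyset}d+\gamma r\right).
$$
The final bound is trivial when $r=0$. Multiplying by $Z(\tau,\emptyset)$ and summing over the types gives twice the objective~\eqref{eq:obj}.
By Claim~\ref{cl:lp}, this is at most $(2+\eps)\OPT_k$.
\end{proof}

\subsection{Constructing the Reserve Clusters}\label{sec:reserve}

This section proves Theorem~\ref{thm:reserve}. We begin with a rounding lemma that loses constant factors. A \emph{site} $f$ has a center
$c_f\in A$ and a positive integer capacity $m_f$.

\begin{lemma}\label{lem:JV}
Suppose that we are given finitely many sites with weights $y_f\ge0$, and for each $x\in A'\subseteq A$ a probability distribution $u_x$ on the
sites with $u_x(f)\le y_f$ for all $f$. Put
$$
U=\sum_{x\in A'}\sum_fu_x(f)\,m_f\,d(x,c_f),\qquad K=\sum_fy_f+3\sum_{x\in A'}\sum_f\frac{u_x(f)}{m_f}.
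$$
One can compute in polynomial time a partition of $A'$ into at most $2K$ clusters of cost at most $12U$.
\end{lemma}

\begin{proof}
If $U=0$, group together the points at distance $0$ from each other. Each group has sites of total weight at least $1$ at distance $0$, so there are
at most $K$ groups. Otherwise, put $\lambda=U/K$ and $\chi(x,f)=m_fd(x,c_f)+3\lambda/m_f$. The triangle inequality gives
\begin{equation}\label{eq:ordered}
\chi(x,f')\le\chi(x,f)+\chi(x',f)+\chi(x',f')\qquad\text{whenever }m_{f'}\le m_f .
\end{equation}

Raise variables $\alpha_x$, for $x\in A'$, from $0$ at a common rate. A site $f$ becomes \emph{tight} when $\sum_x(\alpha_x-\chi(x,f))_+=\lambda$.
Freeze $\alpha_x$ as soon as $\alpha_x\ge\chi(x,f)$ for some tight site $f$, and call this site the \emph{witness} of $x$. At the end, the sum for
every site is at most $\lambda$, so
$$
\sum_x\alpha_x\le\sum_x\sum_fu_x(f)\bigl(\chi(x,f)+(\alpha_x-\chi(x,f))_+\bigr)\le U+\lambda K=2U .
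$$
Say that $x$ \emph{pays} for $f$ if $\alpha_x>\chi(x,f)$. Every point that pays for a tight site is frozen by the time the site becomes tight. Hence,
if $x'$ pays for the witness of $x$, then $\alpha_{x'}\le\alpha_x$.

Scan the tight sites in order of non-decreasing capacity. Keep a site unless some point pays both for it and for a site that was already kept.
If $x$ pays for a kept site $f$, then $f$ is unique, and we assign $x$ to it. In this case $\chi(x,f)+3(\alpha_x-\chi(x,f))\le3\alpha_x$.
Otherwise, let $f$ be the witness of $x$. If $f$ was kept, assign $x$ to $f$. If not, some $x'$ pays for $f$ and for a kept site $f'$ with
$m_{f'}\le m_f$. Assign $x$ to $f'$, and note that $\chi(x,f')\le\alpha_x+2\alpha_{x'}\le3\alpha_x$ by Equation~\eqref{eq:ordered}. Let $F$ be
the set of kept sites, and let $f(x)$ be the site of $x$. Each kept site is paid exactly $\lambda$, so
$$
3\lambda\Bigl(|F|+\sum_x\frac1{m_{f(x)}}\Bigr)+\sum_xm_{f(x)}\,d(x,c_{f(x)})\le3\sum_x\alpha_x\le6U .
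$$
Split the points assigned to each site $f$ into as few clusters of at most $m_f$ points as possible. The number of clusters is at most the expression in
parentheses, hence at most $2U/\lambda=2K$. By the triangle inequality through the centers, their cost is at most twice the last sum on the left,
hence at most $12U$.
\end{proof}

For each fractional cluster $p$, let $m_p$ be the least power of two that is at least $|p|$. Let $c_p\in A$ minimize $D(\cdot,p)$, and put
$r_p=D(c_p,p)/|p|$. For every $x$ we have
\begin{equation}\label{eq:center}
r_p\le\frac{D(x,p)}{|p|}\qquad\text{and}\qquad d(x,c_p)\le\frac{D(x,p)}{|p|}+r_p\le\frac{2D(x,p)}{|p|}.
\end{equation}
Call $p$ \emph{diffuse} if $h_p\le\frac12$. The other fractional clusters have total weight at most $2\bh$. The diffuse ones may have total weight $k$, but
a few of them can represent all the others.

\begin{lemma}\label{lem:anchors}
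One can select at most $\delta k$ diffuse clusters, called \emph{anchors}, so that every diffuse $p$ has an anchor $p^*$ with $m_{p^*}=m_p$ and
$d(c_p,c_{p^*})\le8r_p$.
\end{lemma}

\begin{proof}
Let $B_p=\{x\colon d(x,c_p)\le4r_p\}$. For each power of two $m$, scan the diffuse clusters with $m_p=m$ in order of non-decreasing $r_p$. Select
$p$ if $B_p$ is disjoint from the balls already selected for this $m$. This gives the distance bound.

By Markov's inequality, at most a quarter of the mass of $p$ lies outside $B_p$. So a diffuse cluster has $\sum_{x\in B_p}g_p(x)\ge|p|/4\ge m_p/8$.
If $g_p(x)>0$, then $g_p(x)<\theta$ and $m_p\ge\delta/\sigma(x)$. Therefore every anchor $p$ satisfies
$$
1\le\sum_{x\in B_p\colon m_p\ge\delta/\sigma(x)}\frac{8\theta}{m_p}.
$$
Sum this over the anchors. A point $x$ appears at most once for each power of two $m\ge\delta/\sigma(x)$, so it contributes at most
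$16\theta\sigma(x)/\delta$. The number of anchors is thus at most $16\theta k/\delta\le\delta k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reserve}]
Put $p^*=p$ if $p$ is not diffuse. By Equation~\eqref{eq:center} and Lemma~\ref{lem:anchors}, for all $x$ and $p$,
$$
m_p\,d(x,c_p)\le4D(x,p)\qquad\text{and}\qquad m_p\,d(x,c_{p^*})\le20D(x,p).
$$

For $A_1$, create a site with center $c_p$ and capacity $5m_p$ for each $p$ that is an anchor or is not diffuse. Give it weight $1$ in the first case,
and weight $\frac32z_p$ in the second. The distribution $u_x$ picks $p$ with probability $z_pa_p(x)/w(x)\le\frac32z_pa_p(x)$ and returns the site of
$p^*$. The hypothesis of Lemma~\ref{lem:JV} holds. Using $|a_p|\le h_pm_p$ and Equation~\eqref{eq:HR},
$$
K\le\delta k+3\bh+\tfrac9{10}\bh\le\delta k+4\bh,\qquad U\le\tfrac32\cdot5\cdot20\sum_pz_p\langle a_p,p\rangle\le150\,\bH .
$$

For $A_2$, create a site for every $p$, with center $c_p$, capacity $m_p/\delta$, and weight $4\theta z_p$. A point $x\in A_2$ has $v(x)\ge\frac14$ by
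Equation~\eqref{eq:wv}. It picks the site of $p$ with probability $z_pg_p(x)/v(x)\le4z_pg_p(x)\le4\theta z_p$. Here
$K\le4\theta k+12\delta k\le13\delta k$ and $U\le16\bQ/\delta$.

Applying Lemma~\ref{lem:JV} to each of the two sets gives the stated bounds.
\end{proof}

\subsection{Sampling the Clusters}\label{sec:sample}

This section proves Theorem~\ref{thm:round}. Put
$$
\rho=\beta-29\delta,\qquad\rho_p=\rho-8h_p,\qquad\rho_0=\rho-8,\qquad\kappa=\frac{5}{2\rho_0}.
$$
Then $\rho_p\ge\rho_0\ge\beta-8.1\ge23.9$ and $\kappa\le0.105$.

\paragraph{The algorithm.}
\begin{enumerate}
\item Independently for each $p$, take a Poisson number of \emph{copies} of $p$, with mean $\rho_pz_p$. Let $V(x)$ be the sum of $g_p(x)/\rho_p$ over all the copies.
\item Each copy of $p$ \emph{marks} each point $x$ independently with probability $a_p(x)\rho_0/\rho_p$. The number $N(x)$ of marks on $x$ is a Poisson
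variable with mean $\rho_0w(x)$.
\item Define a weight $b_x$ for each mark on $x$, and a multiplier $\xi_x$ for its light entries:
\begin{align*}
b_x&=\frac{w(x)}{N(x)},&\xi_x&=1&&\text{if }x\in A_1,\\
b_x&=\frac{1+\kappa}{\rho_0},&\xi_x&=\frac{(1-b_xN(x))_+}{1-w(x)}&&\text{if }x\in A_2 .
\end{align*}
For $x\in A_1$, the weight $b_x$ is used only when $N(x)\ge1$. Each copy of $p$ defines a vector $q$, where $q(x)=b_x$ if this copy marks $x$, and
$q(x)=\xi_xg_p(x)/\rho_p$ otherwise.
\item Call $x$ \emph{missed} if $V(x)<v(x)-\delta$, or if $x\in A_1$ and $N(x)=0$. Cluster the missed points according to $\mathcal B_1$ and $\mathcal B_2$.
Cluster the other points by applying Lemma~\ref{lem:soft} to the vectors $q$.
\end{enumerate}

\begin{claim}\label{cl:cover}
If $x$ is not missed, then $\sum_qq(x)\ge1-6\delta$. A point of $A_2$ is missed with probability at most $\delta^2$, and a point of $A_1$ with
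probability at most $\delta^2+e^{-2\rho_0/3}$.
\end{claim}

\begin{proof}
If $x$ is not missed, then $V(x)\ge1-w(x)-2\delta$ by Equation~\eqref{eq:wv}. For $x\in A_1$, the sum is $w(x)+V(x)\ge1-2\delta$. For $x\in A_2$, we have
$V(x)/(1-w(x))\ge1-6\delta$, so the sum is at least $b_xN(x)+(1-6\delta)(1-b_xN(x))_+\ge1-6\delta$.

The variable $V(x)$ has mean $v(x)$ and variance $\sum_pz_pg_p(x)^2/\rho_p\le\theta=\delta^4$. By Chebyshev's inequality,
$\Pr[V(x)<v(x)-\delta]\le\delta^2$. Finally, $\Pr[N(x)=0]=e^{-\rho_0w(x)}$.
\end{proof}

\begin{claim}\label{cl:moments}
Let $b_x^+$ be the value of $b_x$ when $N(x)$ is replaced by $N(x)+1$. For every $x$, we have $\E\xi_x^2\le1$ and
$\E(b_x^+)^2\le(1+\kappa)^2/\rho_0^2$.
\end{claim}

\begin{proof}
Write $w=w(x)$ and $N=N(x)$. For $x\in A_2$ only the first bound needs proof. We have
$$
\E(1-b_xN)^2=(1-w-\kappa w)^2+\frac{(1+\kappa)^2w}{\rho_0}
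=(1-w)^2-\kappa w\left(2(1-w)-\kappa w-\tfrac25(1+\kappa)^2\right).
$$
The last factor is at least $\frac23-0.07-0.49>0$, so $\E\xi_x^2\le1$.

For $x\in A_1$ only the second bound needs proof. For integers $j\ge1$ we have $\frac1{j^2}\le\frac1{j(j+1)}+\frac3{j(j+1)(j+2)}$. A Poisson variable
satisfies $\E\frac{1}{(N+1)\cdots(N+i)}\le(\E N)^{-i}$. Therefore
$$
\rho_0^2\,\E\frac{w^2}{(N+1)^2}\le1+\frac3{\rho_0w}\le1+\frac{9}{2\rho_0}\le(1+\kappa)^2 ,
$$
as required.
\end{proof}

\begin{lemma}\label{lem:sampled}
The vectors $q$ satisfy
$$
\E\sum_qQ(q)\le\sum_p\frac{z_p}{\rho_p}\left(Q(g_p)+(1+\kappa)^2H_\theta(p)\right).
$$
\end{lemma}

\begin{proof}
Classify the copies by the pair $(p,I)$, where $I$ is the set of points that the copy marks. The numbers of copies in the different classes are
independent Poisson variables. A Poisson variable $X$ satisfies $\E[X\,F(X)]=\E X\cdot\E F(X+1)$ for every non-negative function $F$. So the expected
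contribution of a class is its expected size times $\E Q(q^+)$, where $q^+$ is the vector of one additional copy from this class that is inserted into the sample.

The insertion raises $N(x)$ by one for $x\in I$, and it changes no other $N(x)$. Thus $q^+(x)=b_x^+$ for $x\in I$, and $q^+(x)=\xi_xg_p(x)/\rho_p$ for
$x\notin I$. Note that $g_p$ vanishes on $I$. By Claim~\ref{cl:moments} and the Cauchy--Schwarz inequality,
$$
\E[q^+(x)q^+(y)]\le t_I(x)\,t_I(y),\qquad\text{where}\quad t_I(x)=\frac{1+\kappa}{\rho_0}\mathbf 1[x\in I]+\frac{g_p(x)}{\rho_p}.
$$
Now average over $I$. The marks on distinct points are independent, and $t_I(x)$ has mean $\bigl((1+\kappa)a_p(x)+g_p(x)\bigr)/\rho_p$. Since $d(x,x)=0$, the
copies of $p$ contribute in expectation at most
$$
\rho_pz_p\cdot\frac{Q\bigl(g_p+(1+\kappa)a_p\bigr)}{\rho_p^2}.
$$
The lemma follows, because $2\langle a_p,g_p\rangle+Q(a_p)\le H_\theta(p)$.
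\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Put $s=1/\rho_0$. We have $\frac1{\rho_p}\le\frac{1+8sh_p}{\rho}\le\frac{1+8s}{\rho}$. By Lemma~\ref{lem:sampled} and Equation~\eqref{eq:HR},
$$
\rho\,\E\sum_qQ(q)\le(\bQ-\bR)+8s\bR+(1+\kappa)^2(1+8s)\bH\le\bQ+\bigl((1+\kappa)^2(1+8s)-1+8s\bigr)\bH ,
$$
where the second inequality uses $\bH\le\bR$ and $8s\le1$. As $\kappa=2.5s$, the coefficient of $\bH$ equals $21s+46.25s^2+50s^3\le23.1s$.

A pair in a reserve cluster is charged only if its points are missed. By Theorem~\ref{thm:reserve} and Claim~\ref{cl:cover}, the expected cost of the missed
points is at most
$$
1800\left(e^{-2\rho_0/3}+\delta^2\right)\bH+192\delta\bQ\le\frac{0.2s}{\rho}\bH+200\delta\bQ .
$$
Here we used that $1800\rho_0(\rho_0+8)e^{-2\rho_0/3}$ is decreasing for $\rho_0\ge23.9$, and is smaller than $0.2$ at $23.9$. Moreover,
$\rho_0\ge\beta-8.1\ge\frac{23.9}{32}\beta$, so $23.3s\le32/\beta$. By Lemma~\ref{lem:soft} and Claim~\ref{cl:cover}, the expected total cost is at most
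$$
\frac{1}{(1-6\delta)^2(\beta-29\delta)}\left(\bQ+\frac{32}\beta\bH\right)+200\delta\bQ .
$$
Choose $\delta$, in terms of $\beta$ and $\eps$ only, so that this is at most $\frac{1+\eps/2}{\beta}\bigl(\bQ+\frac{32}{\beta}\bH\bigr)$. By Markov's inequality,
the cost satisfies the bound of the theorem with probability at least $\eps/4$.

The number of copies is a Poisson variable with mean at most $\rho k-8\bh$. It exceeds its mean by more than $\delta k$ with probability at most
$\beta/(\delta^2k)$, which is at most $\eps/8$ if $k_0$ is large enough. Otherwise, the total number of clusters is at most
$$
(\rho k-8\bh+\delta k)+(8\bh+28\delta k)=\beta k .
$$
So one run succeeds with probability at least $\eps/8$. Repeat it $O(n/\eps)$ times, and return the cheapest outcome that has at most $\beta k$ clusters.
\end{proof}

\section{Conditional Lower Bounds}\label{sec:lb}

Section~\ref{sec:lbprelim} states the hypothesis and the known reduction that we start from. Section~\ref{sec:lbmain} proves the formal version of
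Theorem~\ref{thm:hard}.

\subsection{Preliminaries}\label{sec:lbprelim}

\begin{hypothesis}[Satisfiability Hypothesis~\cite{SH90}]\label{hyp:SH}
For every $c<1$, no algorithm decides the satisfiability of 3-CNF formulas with $N$ clauses in time $2^{O(N^c)}$.
\end{hypothesis}

We use only the case $c=4/5$. Our reduction is deterministic. To rule out randomized approximation algorithms as well, we read the hypothesis as applying
to randomized algorithms.

\begin{theorem}[Manurangsi~\cite{Man17}, with Dinur~\cite{Din07}]\label{thm:dks}
For every $\eta>0$, there is an algorithm that maps a 3-CNF formula with $N$ clauses, in time $2^{O(N^{4/5})}$, to a graph $G$ and an integer $m\le|V(G)|$ such that:
\begin{description}
\item[Completeness:] If the formula is satisfiable, then $G$ has a clique of size $m$.
\item[Soundness:] Otherwise, every $m$ vertices of $G$ span at most $\eta\binom m2$ edges.
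\end{description}
\end{theorem}

This is the unconditional part of~\cite{Man17}, with the following parameters. The PCP theorem of~\cite{Din07} gives a formula on
$N'=N(\log N)^{O(1)}$ variables, with bounded occurrence and a constant gap. The vertices of $G$ are the assignments to sets of $\ell$ variables, and
$m=\binom{N'}{\ell}$. The soundness theorem of~\cite{Man17} bounds the density of every $m$ vertices by $2^{-\Omega(\ell^4/N'^3)}$. We take $\ell$ to be a
large constant multiple of $N'^{3/4}$, so that $G$ has $2^{O(N'^{3/4}\log N')}$ vertices.

\subsection{Lower Bound for Min-Sum}\label{sec:lbmain}

\begin{theorem}\label{thm:gap}
Assume Hypothesis~\ref{hyp:SH}. For every $\beta\ge1$ and $\eps>0$, no polynomial time algorithm that receives a metric with distances $1$ and $2$, an
integer $k$, and a number $B$ can distinguish between the following two cases:
\begin{description}
\item[Completeness:] Some partition into at most $k$ clusters has cost at most $B$.
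\item[Soundness:] Every partition into at most $\beta k$ clusters has cost more than $\frac{2-\eps}{\beta}B$.
\end{description}
\end{theorem}

\begin{proof}
We choose the constants in the following order. Take $\nu\in(0,1)$ so small that
\begin{equation}\label{eq:nu}
\frac{2-\nu}{\beta(1+\nu)}-2\nu>\frac{2-\eps}{\beta}(1+\nu).
\end{equation}
Take an integer $t$ that is sufficiently large in terms of $\nu$, and a number $\phi\le\nu^2/8$ whose reciprocal is a positive integer. Put
$\eta=\phi\nu^3/(4t^2)$, and let $(G,m)$ be given by Theorem~\ref{thm:dks}. We may assume that $m$ exceeds any prescribed constant, since otherwise
exhaustive search decides in polynomial time whether $G$ has a clique of size $m$. The construction below takes time polynomial in the size of $G$. So an
algorithm as in the theorem would decide satisfiability in time $2^{O(N^{4/5})}$.

\paragraph{Construction of Point-set.}
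Add isolated vertices to $G$ so that its vertex set is $\FF_q$, for a prime $q$ that is at most twice the original number of vertices. This preserves both
cases of Theorem~\ref{thm:dks}. For $i\in\FF_q$, let $v_i=(1,i,i^2,i^3)$. Any four of these vectors are linearly independent. By a \emph{line} we mean a set
$\{x+av_i\colon a\in\FF_q\}\subseteq\FF_q^4$. There are $q^4$ lines, and two distinct lines share at most one element.

Let $x_1$ denote the first coordinate of $x$. On a line with direction $v_i$, the map $x\mapsto x_1+i$ is a bijection onto $\FF_q$. We use it to put a copy of
$G$ on the line. Two elements of $\FF_q^4$ are \emph{adjacent} if they lie on a common line and are adjacent in its copy of $G$.

Let $A=\FF_q^4\times\{1,\dots,t\}$, and call the first component of a point its \emph{base}. A point lies on a line if its base does, and two points are adjacent
if their bases are. Distinct points are at distance $1$ if they are adjacent, and at distance $2$ otherwise. Put
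$$
n=tq^4,\qquad k=\lceil n/m\rceil,\qquad B=(1+\nu)nm .
$$
As $m\le q$, we have $n\le km\le(1+1/t)n\le(1+\nu)n$.

\paragraph{Completeness Analysis.}
Fix a clique of size $m$ in $G$. Every line carries a copy of it. An element $x\in\FF_q^4$ lies on one line in each direction $v_i$, and its labels $x_1+i$ on these
lines run through $\FF_q$. Hence $x$ belongs to exactly $m$ of the $q^4$ copies of the clique.

Choose $k$ of these copies independently and uniformly, and open one cluster for each choice. The number $N_x$ of choices that contain $x$ is binomial, with mean
$km/q^4\in[t,t+1]$. Put $\min\{t,N_x\}$ of the points with base $x$ into distinct clusters among these $N_x$. The expected number of points with base $x$ that
are left over is
$$
\E(t-N_x)_+\le\E|N_x-\E N_x|\le\sqrt{t+1}\le2\sqrt t .
$$
So for some outcome, at most $2n/\sqrt t$ points are left over in total. Spread them evenly over the clusters. Each cluster now consists of at most $m$ pairwise adjacent
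points and at most $um$ other points, where $u=2/\sqrt t+1/m$. The total cost is at most
$$
km^2(1+4u+2u^2)\le(1+1/t)(1+4u+2u^2)\,nm\le B,
$$
provided that $t$ and $m$ are large enough.

\paragraph{Soundness Analysis.}
We first show that every $S\subseteq A$ of size $s\ge\nu m$ contains at most $\nu s^2$ ordered pairs of adjacent points. Since $m$ is large, we may assume that
$s>3t/\phi^2$. Call a line \emph{rich} if at least $\phi s$ points of $S$ lie on it.

There are fewer than $2/\phi$ rich lines. Indeed, two lines share at most $t$ points, so $2/\phi$ rich lines would together contain at least
$2s-2t/\phi^2>s$ points of $S$. By averaging over subsets of size $m$, any set of at most $s$ vertices of $G$ spans at most
$\eta\max\{m,s\}^2\le\eta s^2/\nu^2$ ordered adjacent pairs. A pair of bases accounts for at most $t^2$ pairs of points. So the number of ordered adjacent pairs of
$S$ on rich lines is at most
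$$
\frac2\phi\cdot t^2\cdot\frac{\eta s^2}{\nu^2}=\frac{\nu s^2}2 .
$$

Let $J$ be the graph on $S$ formed by the remaining adjacent pairs. We bound its size by counting common neighbors. Consider two points of $S$ with distinct bases
$x$ and $y$, and a common neighbor in $J$ with base $z$. Then $z-x=av_i$ and $y-z=a'v_j$ for some $i,j$ and some nonzero $a,a'$. If $i=j$, the neighbor lies on the
unique line through $x$ and $y$. This line is not rich, because it contains an edge of $J$. So there are fewer than $\phi s$ such neighbors. If $i\ne j$, then
$y-x=av_i+a'v_j$. As any four directions are independent, this representation is unique up to the order of its two terms. So there are at most two choices for $z$,
and at most $2t$ such neighbors. Finally, at most $ts$ ordered pairs of points of $S$ have equal bases, and each has at most $s$ common neighbors. Therefore
$$
\sum_{P\in S}\deg_J(P)^2\le s^2(\phi s+2t)+ts^2\le2\phi s^3 .
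$$
By the Cauchy--Schwarz inequality, $\sum_{P\in S}\deg_J(P)\le\sqrt{2\phi}\,s^2\le\nu s^2/2$. Together with the rich lines, this proves the bound of $\nu s^2$.

It follows that a cluster of size $s\ge\nu m$ costs at least $2s(s-1)-\nu s^2\ge(2-\nu)s^2-2\nu ms$. The last expression is also a lower bound when $s<\nu m$,
because it is then at most $0$. The sizes of the clusters sum to $n$, so a partition into at most $\beta k$ clusters costs at least
$$
(2-\nu)\frac{n^2}{\beta k}-2\nu mn\ge\left(\frac{2-\nu}{\beta(1+\nu)}-2\nu\right)nm>\frac{2-\eps}{\beta}B,
$$
where the last inequality is Equation~\eqref{eq:nu}.
\end{proof}

\end{document}
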